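\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\bs}{\backslash}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
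\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Linear periods and Tate classes on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cuspidal representation of $\GL_{2n}$ of symplectic type gives rise to Tate classes in the middle cohomology of unitary Shimura varieties of signature $(2n-2k,2k)$. We prove that these classes are algebraic, for all $n$ and $k$, over abelian totally real fields and under local hypotheses. No hypothesis on $L$-values is made. The proof compares intersection numbers with a relative trace formula for twisted linear periods, and produces a nonvanishing anticyclotomic twist by $p$-adic methods.
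\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Tate classes}
Let $F$ be a totally real field with ring of ad\`eles $\A$, let $E$ be a totally imaginary quadratic extension of $F$, and let $\eta$ be the associated quadratic character. Let $\pi$ be a cuspidal automorphic representation of $\GL_{2n}(\A)$ such that $L(s,\pi,\wedge^2)$ has a pole at $s=1$. Suppose that its archimedean components have the infinitesimal character of the trivial representation, and that its base change $\Pi$ to $E$ is cuspidal. After fixing $\C\simeq\overline{\Q}_\ell$, one attaches to $\pi$ a Galois representation $V$ with an alternating pairing $V\times V\to\overline{\Q}_\ell(1)$.

Let $W$ be a Hermitian space over $E$ of signature $(2n-2k_\tau,2k_\tau)$ at each real place $\tau$ of $F$, with at least one $k_\tau$ equal to zero. Put $G=\U(W)$, and let $\cD$ be the space of maximal negative definite subspaces of $W\otimes_\Q\mathbb R$. For a neat open compact $K\subset G(\A_f)$, the Shimura variety
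\[
\Sh_K=G(F)\bs \cD\times G(\A_f)/K
\]
is smooth and projective of dimension $2d$, where $d=\sum_\tau 2k_\tau(n-k_\tau)$. Write $H^{2d}(\Sh_K)[\pi]$ for the part of its cohomology on which the Hecke operators at almost all split places act as they do on $\pi$. If only one $k_\tau=k$ is nonzero, the Galois representation occurring in $H^{2d}(\Sh_K)(d)[\pi]$ is $(\wedge^{2k}V)(-k)$. It contains an invariant line, spanned by the $k$-th power of the symplectic form. The same happens for the other signatures, and Tate's conjecture leads one to expect the following.

\begin{conj}\label{conj}
If $H^{2d}(\Sh_K)[\pi]$ is not zero, then it contains a nonzero linear combination of classes of algebraic cycles.
\end{conj}

There are natural candidates. Let $W=W_1\oplus W_2$ be an orthogonal decomposition in which both summands have signature $(n-k_\tau,k_\tau)$ at every $\tau$. The symmetric domain $\cD_H$ of $H=\U(W_1)\times\U(W_2)$ has dimension $d$. We call the image of $\cD_H\times\{g\}$ in $\Sh_K$, for $g\in G(\A_f)$, a \emph{linear cycle}.

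The following hypotheses are in force for the rest of the paper.

\begin{assumption}\label{ass}
\begin{enumerate}
\item $E/F$ is unramified at all finite places. Each inert place has residue characteristic larger than $1$ plus its absolute ramification index. The space $W$ has a self-dual lattice at each finite place.
\item $\pi$ is unramified at the inert places, and supercuspidal at some split place $v_1$.
\item $F$ is abelian over $\Q$.
\end{enumerate}
\end{assumption}

For example, one may take $F=\Q(\sqrt{77})$ and $E=F(\sqrt{-7})$. Let $\sigma=\otimes\sigma_v$ be the representation of $G(\A_f)$ with $\sigma_v=\pi_v$ at split places, and with $\sigma_v$ the spherical representation of base change $\Pi_v$ at inert places. Call $K=\prod K_v$ \emph{standard} if it is neat and $K_v$ is the stabilizer of a self-dual lattice for all inert $v$. Call an inert place \emph{regular} if the $2n$ Satake parameters of $\Pi$ there are distinct.

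\begin{theorem}\label{thm:main}
If $\sum_\tau k_\tau$ is odd, assume that there is a regular inert place. Then for every standard $K$, the span of the classes of linear cycles contains a Hecke submodule of $H^{2d}(\Sh_K,\C)[\pi]$ isomorphic to $\sigma^K$. In particular Conjecture~\ref{conj} holds for $\Sh_K$.
\end{theorem}

\begin{theorem}\label{thm:tate}
Suppose that $W$ is indefinite at exactly one real place, and that the image of the Galois group in $\GSp(V)$ is Zariski dense. Let $K$ be standard. Then over any number field containing the reflex field, every Tate class in $H^{2d}(\Sh_{K,\overline{\Q}},\overline{\Q}_\ell(d))[\pi]$ is a linear combination of classes of algebraic cycles.
\end{theorem}

The model for these results is the theorem of Harder, Langlands and Rapoport on Hilbert modular surfaces \cite{HLR}. For unitary Shimura varieties of large dimension, Bergeron, Millson and M{\oe}glin \cite{BMM} proved cases of the Hodge and Tate conjectures in degrees far from the middle, where the cohomology is nontempered. The classes considered here are stable and tempered, and exist only in the middle degree. The first case not related to an orthogonal group is that of cycles of codimension four on the eightfolds attached to $\U(4,2)$.

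The period in \cite{HLR} is the residue of an $L$-function, and so it is nonzero whenever the Tate class exists. The period over a linear cycle is a unitary form of the twisted linear period of Xue and Zhang \cite{XZ}. As in Waldspurger's theorem, it also involves a central value $L(\frac12,\Pi\otimes\chi)$, where the character $\chi$ weights the connected components; cf.\ \cite{CG}. This value may vanish. We therefore need the following result.

\begin{theorem}\label{thm:nv}
Let $S$ be a finite set of places of $E$. There is a nontrivial finite order character $\chi$ of $\A_E^\times/E^\times\A^\times$, trivial at the places in $S$ and ramified only at split places, such that $L(\frac12,\Pi\otimes\chi)\neq0$.
\end{theorem}

For $n=1$, nonvanishing theorems of this kind go back to Waldspurger's formula; see \cite{CV} for much finer ones. An analytic approach to ring class twists in higher rank is proposed in \cite{VO}.

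\begin{remark}
We do not prove Conjecture~\ref{conj} in general. Parts (1) and (2) of Assumption~\ref{ass} allow us to use a simple trace formula without a general smooth transfer. The supercuspidal place also makes $V$ irreducible. Part (3) enters only through Leopoldt's conjecture for $F$, which is Brumer's theorem \cite{Br}.
\end{remark}

\subsection{The relative trace formula}
In \cite[\S1.2]{XZ}, Xue and Zhang mention a distribution on $\GL_{2n}(\A_E)$ built from a linear period and a unitary period. They set it aside because its stabilizers are unitary tori, whereas those in their problem are tori in $\GL_n$. Unitary tori are exactly the stabilizers of the points at which two linear cycles meet. We compare that distribution, with an arbitrary twist $\chi$, first to a relative trace formula on the definite unitary group and then to intersection numbers on $\Sh_K$.

A comparison of the first kind is predicted by the framework of Getz and Wambach \cite{GW}. For trivial $\chi$, Leslie, Xiao and Zhang \cite{LXZ1,LXZ2} showed by a different trace formula, under similar local hypotheses, that $L(\frac12,\Pi)\ne0$ implies the nonvanishing of a period on some unitary group. We need nontrivial $\chi$ and a prescribed group. Our fundamental lemma is deduced from their main local theorem.

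Theorem~\ref{thm:nv} is proved by showing that a central zero produces a Selmer class, and that a suitable twist has no Selmer classes. The first step follows the strategy of Skinner--Urban \cite{SU} and Bella\"iche--Chenevier \cite{BC1}. Our weights are too singular for the theorem of \cite{SU}, and we deform a singular holomorphic theta lift in place of an Eisenstein series. The second step is in the spirit of Mazur--Rubin \cite{MR}, but takes place in characteristic zero and needs no hypothesis on the residual image. The two are joined by a parity argument in a family, an idea taken from Nekov\'a\v{r} \cite{Ne}.

\subsection{Notation and Convention}\label{ss:conv}
We write $c$ or a bar for complex conjugation, $\Gamma_E$ for the absolute Galois group of $E$, and $[H]=H(F)\bs H(\A)$. Since $\eta(-1)=1$, Assumption~\ref{ass} forces $[F:\Q]$ to be even. For each split place $v$ we fix a place $w$ above it, and use it to identify unitary groups with general linear groups. At inert places, spherical refers to the stabilizer of a self-dual lattice. Such stabilizers, the groups $\GL_n(\fo)$, and compact real groups have volume one.

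Put $G_0=\U(1_{2n})$ and $H_0=\U(1_n)\times\U(1_n)$. Then $G_0(\A_f)\simeq G(\A_f)$. We use base change and descent for unitary groups \cite{La}, and the endoscopic classification for generic parameters \cite{Mok,KMSW}. Together with strong multiplicity one at split places \cite{Ra}, they give the following. Suppose that an automorphic representation of $G_0$, or a cohomological one of $G$, agrees with $\pi$ at almost all split places, and is spherical at every inert place that is not regular. Then its finite part is $\sigma$. On $G_0$ it is trivial at infinity, and it occurs with multiplicity one; we denote it again by $\sigma$.

We also use the Galois representations attached to regular algebraic conjugate self-dual cuspidal representations, with their purity and local--global compatibility \cite{Car}, and their sign \cite{BC2}. Uniformizers correspond to geometric Frobenius elements. The cyclotomic character has Hodge--Tate weight $1$.

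In Sections~\ref{sec:geom}--\ref{sec:FL}, $\chi$ is a finite order character of $\A_E^\times/E^\times\A^\times$, trivial above $v_1$ and ramified only at split places. It is then trivial at every nonsplit place. Define a character $\chi_1$ of $[\U(1)]$ by $\chi_1(z/\bar z)=\chi(z)$.

\section{Relative trace formulae: the geometric side}\label{sec:geom}

\subsection{Orbits}\label{ss:orbits}
The following discussion applies over $F$ and over its completions. Let $e,e'$ be idempotents of rank $n$ on a free $E$-module $M$ of rank $2n$. The operator $u=(e+e'-1)^2$ commutes with both. In the cases below, its characteristic polynomial on $eM$ has coefficients in $F$; we denote this polynomial also by $u$. It is \emph{regular} if it is separable and does not vanish at $0$ or $1$, and \emph{elliptic} if it is moreover irreducible. In the regular case put $L=F[u]$. Using the isomorphism $(1-e)e':eM\to(1-e)M$, we may write
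\begin{equation}\label{eq:model}
M=(L\otimes E)^2,\qquad e=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad e'=\begin{pmatrix}u&u(1-u)\\1&1-u\end{pmatrix}.
\end{equation}

The nondegenerate Hermitian forms for which $e$ and $e'$ are self-adjoint are the forms $h_t$, $t\in L^\times$, obtained by composing the form $\mathrm{diag}(t,tu(1-u))$ with the trace from $L$ to $F$. We have $(e-e')^2=1-u$ and $(e-e')e=(1-e')(e-e')$. Hence the forms for which the adjoint of $e$ is $1-e'$ are
\[
x_t=h_t((e-e')\,\cdot\,,\,\cdot\,).
\]
In both cases the isomorphism classes correspond to the classes of $t$ modulo norms from $L\otimes E$, and the automorphism group is the norm one torus $T_u$ of $L\otimes E/L$.

Locally, let $s(t)$ be the value of $\eta$ on the determinant of $h_t|_{eM}$. Suppose that $L$ is a totally real number field. By class field theory, the global classes $t$ correspond bijectively to the families $(t_v)$ of local classes, almost all trivial, with
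\begin{equation}\label{eq:hasse}
\textstyle\prod_v s(t_v)=1 .
\end{equation}

Now take $G=\U(W_1\oplus W_1)$ and $H=\U(W_1)\times\U(W_1)$, which includes the pair $(G_0,H_0)$. Let $e$ be the first projection. To $\gamma\in G$ we attach $e'=\gamma e\gamma^{-1}$. The regular double cosets in $H\bs G/H$ correspond to those $(u,t)$ for which the images and kernels of $e$ and $e'$ are all isometric to $W_1$.

Let $X$ be the variety of nondegenerate Hermitian matrices of size $2n$. The group $G'=\mathrm{Res}_{E/F}\GL_{2n}$ acts by $x\cdot g={}^t\bar g x g$. Let $H'=\mathrm{Res}_{E/F}(\GL_n\times\GL_n)$. To $x\in X$ we attach the first projection $e$ of $E^n\oplus E^n$ and $e'=1-x^{-1}ex$. The regular $H'$-orbits correspond to all pairs $(u,t)$.

\subsection{Matching of test functions}
Define characters of $H(\A)$ and $H'(\A)$ by
\[
\xi(h_1,h_2)=\chi_1(\det h_1/\det h_2),\qquad \xi'(h_1,h_2)=\chi(\det h_2/\det h_1).
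\]
For $f\in C_c^\infty(G_0(\A))$ and $\Phi\in C_c^\infty(X(\A))$ consider
\[
J(f)=\iint_{[H_0]^2}\sum_{\gamma\in G_0(F)}f(h^{-1}\gamma h')\xi(h^{-1}h')\rd h\rd h',\qquad
I(\Phi)=\int_{[H']}\sum_{x\in X(F)}\Phi(x\cdot h)\xi'(h)\rd h .
\]
The second integral will converge absolutely for the functions that we use.

In terms of $n\times n$ blocks, define local transfer factors on the regular loci by
\[
\kappa(\gamma)=\chi_1(\det\gamma_{11}/\det\gamma_{22}),\qquad \kappa'(x)=\chi(\det x_{12})\,\eta(\det x_{11}).
\]
They satisfy the product formula. Moreover $\kappa(h^{-1}\gamma h')=\xi(h^{-1}h')\kappa(\gamma)$ and $\kappa'(x\cdot h)=\xi'(h)\kappa'(x)$. Let $O(u,t,f_v)$ be the integral of $f_v\kappa$ over the orbit $T_u\bs(H\times H)$ with invariants $(u,t)$, and zero if there is no such orbit. Let $O'(u,t,\Phi_v)$ be the integral of $\Phi_v\kappa'$ over the orbit $T_u\bs H'$. Put
\[
SO(u,f_v)=\sum_tO(u,t,f_v),\qquad SO'(u,\Phi_v)=\sum_tO'(u,t,\Phi_v).
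\]
We say that $f_v$ and $\Phi_v$ \emph{match} if these sums agree for all regular $u$. The next theorem is proved in Section~\ref{sec:FL}.

\begin{theorem}\label{thm:FL}
At an inert place, $\id_{G_0(\fo_v)}$ and $\id_{X(\fo_v)}$ match.
\end{theorem}

At a split place, put $\gamma=x_w^{-1}\left(\begin{smallmatrix}&1_n\\1_n&\end{smallmatrix}\right)$. The map $x\mapsto\gamma$ identifies the action of $H'$ on $X$ with that of $H_0\times H_0$ on $G_0$, and we transport measures accordingly. It preserves $e'$, and
\[
\kappa(\gamma)=\chi_w(\det x_{w,12}/\det x_{w,21})=\kappa'(x).
\]
So $\Phi_v(x)=f_v(\gamma)$ matches $f_v$.

At each real place we fix once and for all a smooth function $f_\tau$ on $G_0(F_\tau)$, with integral one and regular support. The roots of $u$ then lie in $(0,1)$. Since $x\mapsto u$ is a submersion on the regular locus, we can fix $\Phi_\tau$, supported over such $u$, with
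\begin{equation}\label{eq:arch}
O'(u,t,\Phi_\tau)=2^{-n}SO(u,f_\tau)\quad\text{for all $2^n$ classes }t.
\end{equation}
Every form in the support of $\Phi_\tau$ has signature $(n,n)$.

We call $f=\otimes f_v$ \emph{good} if it has these archimedean components, if $f_v=\id_{G_0(\fo_v)}$ for inert $v$, and if $f_{v_1}$ is the restriction of a matrix coefficient of $\pi_{v_1}$ to the set $0\le\val\det<2n$. Let $\Phi=\otimes\Phi_v$ be the matching function just described.

\begin{prop}\label{prop:geom}
If $f$ is good, then
\[
J(f)=\sum_u\vol([T_u])\prod_vSO(u,f_v)=2I(\Phi),
\]
and only those $u$ which are elliptic over $F_{v_1}$ contribute.
\end{prop}

\begin{proof}
By the conditions at infinity, only regular $u$ with $L$ totally real occur, so $[T_u]$ is compact. Only finitely many orbits meet the supports. Hence both distributions converge absolutely and unfold.

Suppose that $u$ is reducible over $F_{v_1}$. Then $M=M_1\oplus M_2$ compatibly with $e$ and $e'$. Let $N=\Hom(M_2,M_1)$, the unipotent radical of a parabolic subgroup. The subgroups of $N$ commuting with $e$ and with $e'$ each have half its dimension. They meet trivially, because $u$ has no common eigenvalue on $M_1$ and $M_2$. So the orbital integral factors through integrals of translates of $f_{v_1}$ over $N$. These vanish by cuspidality.

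We may therefore assume that $L$ is a field. On $G_0$, every contributing $t_v$ has $s(t_v)=1$, so \eqref{eq:hasse} is automatic. This gives the first equality. On $X$, condition \eqref{eq:hasse} turns the sum over $t$ into
\[
\frac12\prod_vSO'(u,\Phi_v)+\frac12\prod_v\sum_{t_v}s(t_v)O'(u,t_v,\Phi_v).
\]
The second product vanishes by \eqref{eq:arch}.
\end{proof}

\subsection{Intersection numbers}
If $\sum k_\tau$ is odd, fix a regular inert place $v_0$. If it is even, ignore all mention of $v_0$. There is a Hermitian space $W_1$ of signatures $(n-k_\tau,k_\tau)$ which has a self-dual lattice exactly at the finite places other than $v_0$. Then $W\simeq W_1\oplus W_1$. We identify $(G,H)$ with $(G_0,H_0)$ at all finite places except $v_0$.

Let $f^\infty=\otimes f_v\in C_c^\infty(G_0(\A_f))$. Suppose that
\begin{equation}\label{eq:support}
\text{$f_{v_1}$ has elliptic support, and $f_{v_0}$ is supported where $u$ is regular and split.}
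\end{equation}
If $L=F_{v_0}^n$, multiplying one coordinate of $t$ by a uniformizer changes the isometry classes of all four subspaces attached to $e,e'$. So every $u$ arising from the support of $f_{v_0}$ also arises from $G(F_{v_0})$. By submersivity there is a function on $G(F_{v_0})$ with the same $SO$ as $f_{v_0}$. Substituting it for $f_{v_0}$ gives a function $\tilde f$ on $G(\A_f)$.

Let $K$ be neat, and small enough that $\tilde f$ is right $K$-invariant. For a sufficiently small open compact $K_H\subset H(\A_f)$, let $Y=H(F)\bs\cD_H\times H(\A_f)/K_H$, and let $i_g:Y\to\Sh_K$ be the finite immersion $[z,h]\mapsto[z,hg]$. The character $\xi$ is a locally constant function on $Y$. Put
\[
Z(\tilde f)=\vol(K_H)\sum_{g\in G(\A_f)/K}\tilde f(g)\,(i_g)_*(\xi^{-1}[Y])\in H^{2d}(\Sh_K,\C).
\]
This is a combination of linear cycles, and it is independent of $K_H$.

\begin{prop}\label{prop:int}
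Under \eqref{eq:support} we have
\[
Z(\tilde f)\cdot\overline{Z(\id_K)}=\prod_\tau\binom{n}{k_\tau}\cdot J(1\otimes f^\infty).
\]
\end{prop}

\begin{proof}
Let $\gamma\in G(F)$ be regular. A point $z$ of $\cD_H\cap\gamma\cD_H$ is a maximal negative subspace stable under $e$ and $e'$. Then $z^\perp$ is stable as well. As both are definite, at every $\tau$ the roots of $u$ lie in $(0,1)$. The stable subspaces are then the sums of the two-dimensional eigenspaces of $u$. Thus the intersection is empty unless all roots lie in $(0,1)$. In that case it is one point, namely the sum of the eigenspaces on which $t$ is negative.

The two tangent spaces meet in the space of maps $z\to z^\perp$ commuting with $e$ and $e'$. This space is zero, since $u$ is separable. So the intersection is transversal.

Only elliptic $\gamma$ contribute to the fibre products $Y\times_{\Sh_K}Y$ that occur. Counting their points, we find that the left hand side equals
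\[
\sum_{\gamma\in H(F)\bs G(F)/H(F)}\#(\cD_H\cap\gamma\cD_H)\int_{T_u(F)\bs H(\A_f)^2}\tilde f(h^{-1}\gamma h')\xi(h^{-1}h')\rd h\rd h'.
\]
Fix $u$, with all roots in $(0,1)$ at every real place. At $\tau$ there are $\binom n{k_\tau}$ possible classes $t_\tau$. At every place, $s(t_v)=\eta_v(\det W_1)$ for the contributing $t_v$, so \eqref{eq:hasse} holds. The contribution of $u$ is therefore
\[
\prod_\tau\binom n{k_\tau}\cdot\vol(T_u(F)\bs T_u(\A_f))\prod_{v\nmid\infty}SO(u,f_v).
\]
Without the binomial factor, this is its contribution to $J(1\otimes f^\infty)$.
\end{proof}

\section{Relative trace formulae: the spectral side}

\subsection{Linear and unitary periods}
For an automorphic form $\varphi$ on $G_0$ put $P(\varphi)=\int_{[H_0]}\varphi(h)\xi(h)^{-1}\rd h$. Then
\[
J(f)=\sum_{\sigma'}J_{\sigma'}(f),\qquad J_{\sigma'}(f)=\sum_\varphi P(\sigma'(f)\varphi)\overline{P(\varphi)},
\]
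where $\varphi$ runs over an orthonormal basis of $\sigma'$.

Let $f$ be good. The integral of $\sum_x\Phi(x\cdot g)$ over the centre of $G'$ is smooth and of uniform moderate growth. It is cuspidal because of $\Phi_{v_1}$, and hence rapidly decreasing. Its spectral expansion gives an absolutely convergent sum $I(\Phi)=\sum_{\Pi'}I_{\Pi'}(\Phi)$ over cuspidal representations of $G'(\A)$ with trivial central character. The support of $\Phi$ lies in the adelic orbit of the split Hermitian form. So $I_{\Pi'}$ is the relative character made from the following two periods.

\begin{itemize}
\item The period over the quasi-split unitary group. It is nonzero if and only if $\Pi'$ is the base change of some $\pi'$ \cite{Ja}. It is then a product of local functionals which, up to scalars, depend only on $\pi'_v$. At an inert place where $\pi'_v$ is unramified, the functional attached to a unimodular form is nonzero on the spherical vector \cite[\S3 and Theorem 10.2]{FLO}.
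\item The period over $(H',\xi')$. It is nonzero if and only if $L(s,\Pi',\wedge^2)$ has a pole at $s=1$ and $L(\frac12,\Pi'\otimes\chi^{-1})\ne0$. It is then a product of normalized local zeta integrals which, up to scalars, depend only on $\Pi'_v$ and $\chi_v$. For unramified data they are nonzero on the spherical vector. See \cite{FJ} and \cite[\S3.1]{XZ}.
\end{itemize}
When both periods are nonzero, we therefore have
\begin{equation}\label{eq:factor}
I_{\Pi'}(\Phi)=C\prod_vI_{\pi'_v}(\Phi_v),\qquad C\neq0,
\end{equation}
with nonzero local distributions $I_{\pi'_v}$.

We now vary $f$ in the spherical Hecke algebras at almost all split places. By Proposition~\ref{prop:geom}, linear independence of characters and \cite{Ra}, we obtain
\begin{equation}\label{eq:spectral}
\sum_{\sigma'\text{ of base change }\Pi'}J_{\sigma'}(f)=2I_{\Pi'}(\Phi).
\end{equation}

\subsection{Nonvanishing of the period}
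As $\pi$ is of symplectic type, $\pi_{v_1}$ has a nonzero $H_0(F_{v_1})$-invariant functional $\ell_1$ \cite{FJ}. It is unique up to a scalar \cite{JR}. Since $\pi_{v_1}$ is supercuspidal, it can be normalized so that
\begin{equation}\label{eq:coef}
\int_{F_{v_1}^\times\bs H_0(F_{v_1})}\langle\pi_{v_1}(h)\phi,\phi'\rangle\rd h=\ell_1(\phi)\overline{\ell_1(\phi')}.
\end{equation}

\begin{prop}\label{prop:period}
If $L(\frac12,\Pi\otimes\chi)\neq0$, then $J_\sigma(f)\ne0$ for some good $f$.
\end{prop}

\begin{proof}
We first show that $I_{\pi_\tau}(\Phi_\tau)\ne0$ for every real $\tau$. This statement does not involve $\chi$, so take $\chi=1$ for the moment. Choose a good $f$ as follows. At $v_1$, take a diagonal matrix coefficient with nonzero integral over $H_0(F_{v_1})$ modulo the centre. At the other finite places, take characteristic functions of open compact subgroups.

Shrink the subgroup at one split place. Then every rational $\gamma$ contributing to $J(1\otimes f^\infty)$ has all roots of $u$ equal to $1$. As $G_0$ is definite, this forces $e=e'$, that is $\gamma\in H_0(F)$. Hence $J(1\otimes f^\infty)\neq0$.

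This number is the sum of the $J_{\sigma'}(f)$ with $\sigma'_\infty$ trivial, and each of these terms is nonnegative. So the left hand side of \eqref{eq:spectral} is positive for some cuspidal $\Pi'$ with $\Pi'_\infty\simeq\Pi_\infty$. Then $\Pi'$ is the base change of some $\pi'$. We have $\pi'_\tau\simeq\pi_\tau$, because the parameter of $\Pi_\tau$ has a unique extension to the Weil group of $\mathbb R$. The claim follows from \eqref{eq:factor}.

Return to the given $\chi$. The function $L(s,\Pi,\wedge^2)=L(s,\pi,\wedge^2)L(s,\pi,\wedge^2\otimes\eta)$ has a pole at $s=1$, and $L(s,\Pi\otimes\chi^{-1})=L(s,\Pi\otimes\chi)$. So \eqref{eq:factor} applies to $\Pi$. Its factors at real and inert places are nonzero. At split places we choose $f_v$ to make them nonzero. At $v_1$ this can be done with a matrix coefficient, since the local distribution factors through $\pi_{v_1}(f_{v_1})$. Now apply \eqref{eq:spectral}.
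\end{proof}

\subsection{Test functions with regular support}

\begin{prop}\label{prop:regular}
If $L(\frac12,\Pi\otimes\chi)\neq0$, then $J_\sigma(1\otimes f^\infty)\ne0$ for some $f^\infty$ which satisfies \eqref{eq:support} and is the unit function at each inert place other than $v_0$.
\end{prop}

\begin{proof}
\emph{The place $v_1$.} By uniqueness, $J_\sigma$ is, as a function of $f_{v_1}$, a multiple of the relative character $\Theta$ of $\ell_1$. It suffices to show that $\Theta$ does not vanish on the elliptic locus. By Propositions~\ref{prop:period} and~\ref{prop:geom} and linear independence of characters, some coefficient $m(g)=\langle\pi_{v_1}(g)\phi,\phi'\rangle$ has a nonzero elliptic orbital integral.

Let $f_1$ have elliptic support. The operator $\pi_{v_1}(f_1)$ has finite rank, so two applications of \eqref{eq:coef} give, as in \cite[Appendix B]{XZ},
\[
\int f_1(\gamma)\iint_{(F_{v_1}^\times\bs H_0(F_{v_1}))^2}m(h^{-1}\gamma h')\rd h\rd h'\rd\gamma=\Theta(f_1)\,\ell_1(\phi)\overline{\ell_1(\phi')}.
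\]
The left hand side is nonzero for a suitable $f_1$.

\emph{The place $v_0$.} We use asymptotics of relative characters, as in \cite{RR}. Choose a factorizable $\varphi\in\sigma$, spherical at all inert places, with $P(\varphi)\neq0$. Put $\varphi'(g)=\varphi(\bar g)$. By multiplicity one, $\varphi'$ lies in $\bar\sigma=\sigma^\vee$. Let $P'$ be the period with the inverse character, so that $P'(g\varphi')=P(\bar g\varphi)$.

Freeze the components of $\varphi$ and $\varphi'$ away from $v_0$. Then $P$ and $P'$ define $H_0(F_{v_0})$-invariant functionals $\ell$ on $\sigma_{v_0}$ and $\ell'$ on $\sigma_{v_0}^\vee$. Choose the split components of $f^\infty$ to act by suitable operators of rank one. Then
\[
J_\sigma(1\otimes f^\infty)=\ell(\sigma_{v_0}(f_{v_0})\ell').
\]

We now drop $v_0$ from the notation. Take $\alpha\in\fo_E^\times$ with $\alpha\bar\alpha=-1$. In terms of the standard basis $(\mathbf e_i)$, the vectors $\mathbf e_i\pm\alpha\mathbf e_{n+i}$ form a hyperbolic basis. It defines a split torus $A$ and opposite Borel subgroups $B^\pm$. Conjugation by $2e-1\in H_0(\fo)$ exchanges $B^\pm$ and inverts $A$. As the residue characteristic is odd, the first congruence subgroup satisfies
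\begin{equation}\label{eq:K1}
K_1=(K_1\cap H_0)(K_1\cap B^\pm).
\end{equation}

Let $\phi,\phi'$ be the spherical components of $\varphi,\varphi'$, and put $\Omega(a)=\ell(a\phi)$ for $a\in A$. The elements $a$, $a^{-1}$ and $\bar a$ are conjugate under $H_0(\fo)$; for $\bar a$, use $\mathrm{diag}(1_n,\alpha\bar\alpha^{-1}1_n)$. Hence $\Omega(a)=\ell'(a^{-1}\phi')$.

Let $\ell_K\in\sigma^\vee$ and $\ell'_K\in\sigma$ be the averages of $\ell$ and $\ell'$ over $K_1$. Let $A^+$ be the cone contracting the unipotent radical of $B^+$. By \eqref{eq:K1},
\begin{equation}\label{eq:Omega}
\Omega(a)=\langle a\phi,\ell_K\rangle=\langle a\ell'_K,\phi'\rangle,\qquad a\in A^+.
\end{equation}
For the same reason, $\Omega(a)$ does not change if $a\phi$ is averaged over the Iwahori subgroup $K_1B^-(\fo)$. The normalized Iwahori--Hecke operators attached to $A^+$ are multiplicative and invertible. Since $\Omega(1)\ne0$, some exponent $\nu$ of $\sigma$ occurs in the asymptotic expansion of $\Omega$.

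The exponents of $\sigma$ have multiplicity one, because $v_0$ is regular. By \eqref{eq:Omega} and Casselman's asymptotic formula for matrix coefficients, $\ell'_K$ has a nonzero $\nu$-component in the Jacquet module, and $\ell_K$ has a nonzero dual component. Hence $\langle a\ell'_K,\ell_K\rangle\ne0$ for some $a$ arbitrarily deep in $A^+$. Take $f_{v_0}=\id_{K_1aK_1}$.

It remains to check the support. By \eqref{eq:K1}, an element $\gamma$ of $K_1aK_1$ lies in $K_1aH_0$. So $(2e'-1)(2e-1)$ lies in $K_1a^2K_1$, and its eigenvalues $\lambda_i^{\pm1}$ have the same valuations as those of $a^2$. The roots $(\lambda_i+\lambda_i^{-1}+2)/4$ of $u$ therefore have distinct negative valuations. Thus $u$ is regular and split.
\end{proof}

\section{Proofs of the main theorems}

In this section we take Theorems~\ref{thm:nv} and~\ref{thm:FL} for granted.

\subsection{Proof of Theorem~\ref{thm:main}}
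Choose $\chi$ by Theorem~\ref{thm:nv}, trivial above $v_1$. Choose $f^\infty$ by Proposition~\ref{prop:regular}. Let $K'$ be a neat level under which $\tilde f$ is invariant, and which is the stabilizer of a self-dual lattice at each inert place other than $v_0$.

Only finitely many systems of Hecke eigenvalues occur in $H^{2d}(\Sh_{K'})$, or in the automorphic forms on $G_0$ which are trivial at infinity and have the level of $f^\infty$. So there is a spherical Hecke operator $T$, supported at split places where all the data are unramified, which takes the value $1$ on $\pi$ and $0$ on all the other systems. Proposition~\ref{prop:int} and \S\ref{ss:conv} give
\[
Z(\tilde f*T)\cdot\overline{Z(\id_{K'})}=\prod_\tau\binom n{k_\tau}\cdot J_\sigma(1\otimes f^\infty)\neq0.
\]
Thus $Z(\tilde f*T)$ is a nonzero combination of linear cycles in $H^{2d}(\Sh_{K'})[\pi]$.

Now pass to the limit over the levels at the split places and at $v_0$. The span of the linear cycles is stable under the groups $G(F_v)$ at these places. By \S\ref{ss:conv}, the $\pi$-part of the cohomology is isotypic of type $\otimes\sigma_v$. So the span contains a copy of this representation. Averaging over $K$ takes linear cycles to combinations of linear cycles on $\Sh_K$, and the theorem follows. \qed

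\subsection{Proof of Theorem~\ref{thm:tate}}
The group $\GSp(V)$ is connected, so the nontrivial coset of $\Gamma_E$ has Zariski dense image in it. By the Chebotarev theorem there is a regular inert place, and Theorem~\ref{thm:main} applies.

We use Kottwitz's description of the cohomology \cite[\S10]{Ko}, which in this case follows from \cite{KSZ} and \cite{KMSW}. It says that the $\pi$-part is $\sigma^K\otimes R$, where the semisimplification of $R$ is a twist of $\wedge^{2k}V$ by a character. The representation $\wedge^{2k}$ of $\mathrm{Sp}_{2n}$ has exactly one constituent of dimension one. So the invariants of an open subgroup of the Galois group in $R$ have dimension at most one. Hence the space of Tate classes has dimension at most $\dim\sigma^K$. Theorem~\ref{thm:main} supplies that many independent algebraic classes. \qed

\section{The fundamental lemma}\label{sec:FL}

In this section $E/F$ is the completion at an inert place, and $q$ is the size of the residue field of $F$.

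\subsection{Reduction to a count of lattices}
Count lattices $\Lambda\subset M$ modulo $T_u(F)$, each weighted by the inverse volume of its stabilizer. Then $SO(u,\id_{G_0(\fo)})$ is the sum over $t$ of the number of lattices stable under $e,e'$ and self-dual for $h_t$. Likewise, $SO'(u,\id_{X(\fo)})$ is the sum over $t$ of $s(t(1-u))$ times the number of lattices stable under $e,e'$ and self-dual for $x_t$.

Both vanish unless $u$ is integral, and both factor according to the idempotents of $\fo[u]$. So we may assume that $1-u$ is either a unit or topologically nilpotent.

If $1-u$ is a unit, then $e-e'$ is an automorphism of every stable lattice. The two notions of self-duality therefore coincide. When a self-dual lattice exists, $s(t(1-u))=s(t)=1$. The theorem follows in this case.

Suppose that $1-u$ is topologically nilpotent. Put $z=u(1-u)$, so that $\fo[z]=\fo[u]$. By \eqref{eq:model}, the stable lattices are the sums $\Lambda_1\oplus\Lambda_2$ with
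\[
z\Lambda_2\subset\Lambda_1\subset\Lambda_2\subset L\otimes E.
\]
Such a lattice is self-dual for $h_t$ if and only if $\Lambda_1$ is self-dual for $t$ and $\Lambda_2$ is self-dual for $tz$. On the other hand, $e+e'-1$ is an automorphism of every stable lattice, and composing $x_t$ with it gives the matrix $\left(\begin{smallmatrix}0&tz\\-tz&0\end{smallmatrix}\right)$. So the lattice is self-dual for $x_t$ if and only if $\Lambda_2$ is the dual of $\Lambda_1$ for $tz$. In that case the sign $s(t(1-u))=s(tz)$ is $-1$ raised to the length of $\Lambda_2/\Lambda_1$.

\subsection{The Hironaka transform}
Let $\phi,\phi'$ be compactly supported $\GL_n(\fo_E)$-invariant functions on nondegenerate Hermitian matrices of size $n$. Let $\GL_n(E)$ act on pairs by $(y_1,y_2)\mapsto(gy_1{}^t\bar g,\ {}^t\bar g^{-1}y_2g^{-1})$. Write $SO(z,\phi\otimes\phi')$ for the sum of the orbital integrals over all orbits on which $y_1y_2$ has the same characteristic polynomial as $z$. Let $\widehat\phi\in\C[X_1^{\pm1},\dots,X_n^{\pm1}]^{S_n}$ be Hironaka's spherical transform \cite{Hi}.

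By \cite[Theorem 1.8]{LXZ1}, $SO(z,\phi\otimes\phi')$ equals a mirabolic orbital integral of the Hecke function on $\GL_n(F)$ with Satake transform $\widehat\phi\,\widehat{\phi'}$. We need only the consequence that it is a linear function of the product $\widehat\phi\,\widehat{\phi'}$.

Let $\phi_i$ be the characteristic function of the integral matrices whose determinant has valuation $i$. Let $\beta_m$ be supported where this valuation is $m$, and assign to a Hermitian lattice the number of self-dual lattices containing it. Put $m=\val\det z$, and take $y_1$ to be the Gram matrix of $tz$ on $\Lambda_1$. The two counts above become
\begin{equation}\label{eq:two}
SO(z,\beta_m\otimes\phi_0)\qquad\text{and}\qquad\sum_{i+j=m}(-1)^iSO(z,\phi_i\otimes\phi_j).
\end{equation}

Up to the harmless substitution $X\mapsto-X$, the transform of the orbit of $\varpi^\lambda$ is
\[
q^{(n-1)|\lambda|/2}(-q)^{-n(\lambda)}P_\lambda(X;-q^{-1}),
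\]
where $P_\lambda$ is the Hall--Littlewood polynomial. By \cite[III.4, Example 1]{Mac} it follows that $\widehat{\phi_i}=q^{(n-1)i/2}h_i(X)$, with $h_i$ the complete symmetric polynomial.

The function $\beta_m$ vanishes for odd $m$. For even $m$, it is obtained from $\phi_0$ by applying the Hecke operator of integral matrices whose determinant has valuation $m/2$. The transform is linear over the Hecke algebra of $\GL_n(E)$, which acts through $X\mapsto X^2$. So $\widehat{\beta_m}=q^{(n-1)m/2}h_{m/2}(X^2)$.

Finally, $\sum_{i+j=m}(-1)^ih_i(X)h_j(X)$ equals $h_{m/2}(X^2)$ for even $m$, and zero for odd $m$. The two expressions in \eqref{eq:two} are therefore equal. This proves Theorem~\ref{thm:FL}. \qed

\section{Selmer groups of twists}

\subsection{Local conditions and parity}\label{ss:sel}
Put $N=2n$. Choose an odd prime $p$, totally split in $E$, such that at every $w\mid p$ the representation $\Pi_w$ is unramified with distinct Satake parameters. Such primes exist by the Chebotarev theorem. Indeed, the Hodge--Tate cocharacter shows that the connected monodromy group of $V$ contains elements with distinct eigenvalues. So a generic element of the connected monodromy group of the sum of the conjugates of $V$ over $\Q$ has distinct eigenvalues on each summand.

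Fix $\C\simeq\overline{\Q}_p$ and a CM type of $E$. They single out one place $\fp=\fp_\tau$ in each conjugate pair above $p$. Our coefficient field is a sufficiently large finite extension $\bL$ of $\Q_p$, with ring of integers $\cO$.

From now on, $\chi$ denotes any character of $\A_E^\times/E^\times\A^\times$ which is unramified at the inert places. Its archimedean components are powers of $z/\bar z$. Let $V_\chi$ be the $p$-adic representation of $\Gamma_E$ attached to $\Pi\otimes\chi|\cdot|^{1/2}$, and let $U$ be any representation of this form. It is absolutely irreducible, because $\pi_{v_1}$ is supercuspidal. We have $U^c\simeq U^*(1)$, and the induction of $U$ to $F$ is symplectic. By purity, $H^*(E_w,U)=0$ for $w\nmid p$, and $H^0(E_w,U)=H^2(E_w,U)=0$ for $w\mid p$.

A \emph{local condition} $\cL$ is a choice of subspaces $\cL_\fp\subset H^1(E_\fp,U)$. Put $\dim\cL=\sum_\fp\dim\cL_\fp$, and let $\cL_{\bar\fp}$ be the annihilator of $\cL_\fp$. Let $\Sel_\cL(U)$ be the space of global classes lying in $\cL_w$ for all $w\mid p$. The Bloch--Kato group $H^1_f(E,U)$ arises from a local condition $\cL_f$, and $\dim\cL_{f,\fp}$ is the number of positive Hodge--Tate weights at $\fp$. Let $\Sel^0(U)$ be the space of global classes which vanish at all $w\mid p$.

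Local duality makes $\bigoplus_{w\mid p}H^1(E_w,U)$ a hyperbolic quadratic space, in which $\bigoplus_w\cL_w$ is Lagrangian. By Poitou--Tate duality, the image $\mathcal M$ of the global cohomology is also Lagrangian. The Lagrangians of a quadratic space fall into two families, so
\[
\delta(U)=\dim\cL+\dim\Big(\mathcal M\cap\bigoplus_w\cL_w\Big)\pmod 2
\]
does not depend on $\cL$. In other words,
\begin{equation}\label{eq:parity}
\dim\Sel_\cL(U)-\dim\Sel^0(U)\equiv\dim\cL+\delta(U)\pmod 2.
\end{equation}

Let $\Gamma^-\simeq\Z_p^{[F:\Q]}$ be the Galois group of the compositum of the anticyclotomic $\Z_p$-extensions of $E$.

\begin{lemma}\label{lem:family}
Let $\chi_0$ be an algebraic character of $\Gamma^-$. If $\Sel^0(U)=\Sel^0(U\otimes\chi_0)=0$, then $\delta(U)=\delta(U\otimes\chi_0)$.
\end{lemma}

\begin{proof}
Consider the universal twist of $U$ over the irreducible scheme $\mathrm{Spec}\,\cO[[\Gamma^-]][1/p]$. Its local and global cohomology, for a fixed finite set of ramified places, is computed by perfect complexes compatible with base change. Remove the closed locus where some $H^0$ or $H^2$, or some local $H^1$ away from $p$, is nonzero. By Poitou--Tate duality, the vanishing of the global $H^2$ is here equivalent to that of $\Sel^0$. So both given points remain. On the remaining connected open set, the spaces $\mathcal M$ form a Lagrangian subbundle. The parity of the dimension of its intersection with the Lagrangian subbundle $\bigoplus_\fp H^1(E_\fp,\cdot)$ is constant.
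\end{proof}

\subsection{Lowering the rank}
Let $S$ be a finite set of places of $E$, stable under $c$, which contains the places above $p$ and generates the class group. Call a character of $\A_E^\times/E^\times\A^\times$ \emph{admissible} if it has $p$-power order, is trivial at the places in $S$, and is ramified only at split places. Twisting by such a character does not change the local cohomology at $p$, nor $\cL_f$.

\begin{prop}\label{prop:twist}
Let $U_1,U_2$ be representations as above, unramified outside $S$. There is a nontrivial admissible $\chi$ such that, for $i=1,2$,
\[
\Sel^0(U_i\otimes\chi)=0\qquad\text{and}\qquad\dim H^1_f(E,U_i\otimes\chi)\le1.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the characters.} Let $\Gamma_0\subset\Gamma_E$ be the subgroup fixing all $p$-power roots of all $S$-units. Let $g\in\Gamma_0$ and $m\ge1$. Take a split prime $\fl$ whose Frobenius element is sufficiently close to $g$. Then $\fo_E/\fl$ contains the $p^m$-th roots of unity, and all $S$-units are $p^m$-th powers in it. So there is a surjection $\lambda:\A_E^\times/E^\times\to\Z/p^m$ which is trivial at $S$, totally ramified at $\fl$, and unramified elsewhere. Put $\psi=\lambda-\lambda\circ c$. The characters factoring through $\psi$ are admissible, and the nontrivial ones are ramified at $\fl$.

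Twist $U_1$ and $U_2$ by one such nontrivial character. An element $g_0\in\Gamma_0$ of the inertia group at $\fl$ now acts on both by a $p$-power root of unity $\zeta\ne1$. All later twists will be ramified only at new primes, so this remains true.

For each $U_i$, consider $\cL_f$ and a second local condition whose dimension has the other parity. By \eqref{eq:parity}, it suffices to make all four Selmer groups have dimension at most one. So suppose that one of them, $\Sel_\cL(U)$, has dimension at least two. We will find a twist which lowers this dimension and does not raise the other three. Let $Q$ be the set of primes outside $S$ at which the representations are now ramified.

\emph{Step 2: the choice of $g$.} Let $x,y$ be cocycles, unramified outside $S\cup Q$, which represent independent classes in $\Sel_\cL(U)$. Put $y'(g)=y(cgc^{-1})$, a cocycle with values in $U^c=U^*(1)$. The class of $x\cup y'$ is trivial at every place. Hence $x\cup y'=\partial z$ for a cochain $z$ with values in $\bL(1)$, unramified outside $S\cup Q$.

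At $w\nmid p$ we have $y'=\partial b_w$ for a unique vector $b_w$, and $z+x\cup b_w$ is a cocycle. By adding to $z$ a combination of Kummer classes of $(S\cup Q)$-units, we arrange that its class is zero for all $w\in Q$. For $g\in\Gamma_0$ with no eigenvalue $1$ on $U^c$, put
\[
h(g)=z(g)+\langle x(g),\,g(g-1)^{-1}y'(g)\rangle .
\]

Let $\cN\subset\Gamma_0$ be the subgroup acting trivially on all $U_i$ and $U_i^c$. The element $g_0$ is central in $\Gamma_E/\cN$, and it acts on $U$ and $U^c$ by $\zeta$ and $\zeta^{-1}$. Thus $U\not\simeq U^c$, and the cohomology of $\Gamma_E/\cN$ with values in either of them vanishes. By inflation--restriction and irreducibility, the image of the homomorphism
\[
\cN\to U^2\oplus(U^c)^2,\qquad \nu\mapsto\big(x(\nu),\,y(\nu),\,x(c\nu c^{-1}),\,y(c\nu c^{-1})\big)
\]
spans the target. Being an additive group, it is Zariski dense.

For $\nu\in\cN$ we have $z(\nu^k)=kz(\nu)-\binom k2\langle x(\nu),y'(\nu)\rangle$. It follows that $h(g_0\nu^k)$ is a polynomial of degree at most two in $k$, in which the coefficient of $k^2$ is
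\[
\frac{1+\zeta}{2(1-\zeta)}\,\langle x(\nu),\,y(c\nu c^{-1})\rangle .
\]
For $h(cg_0\nu^kc^{-1})$, the coefficient is similarly a nonzero multiple of $\langle x(c\nu c^{-1}),y(\nu)\rangle$. These two quadratic forms involve independent variables. So we can fix $g=g_0\nu^k$ with
\begin{equation}\label{eq:h}
h(g)\ne\pm h(cgc^{-1}).
\end{equation}

Choose $\fl$ and $\psi$ as in Step 1, for this $g$ and a large $m$. Below, $C$ denotes various constants independent of $m$ and $\fl$.

\emph{Step 3: an obstruction.} Fix a stable lattice $T\subset U$, and scale $x,y',z$ to be integral. Let $B=(\cO/p^m)[\epsilon]/(\epsilon^2)$, with $\Gamma_E$ acting through $1+\epsilon\psi$. Suppose that $p^jx+\epsilon x_1$ is a cocycle with values in $T\otimes B$, unramified outside $\Sigma=S\cup Q\cup\{\fl,\bar\fl\}$. Suppose also that at each $w\mid p$, the cocycle $x_1$ is the reduction of a $T$-valued cocycle with class in $\cL_w$. We claim that
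\begin{equation}\label{eq:obs}
j\ge m-C.
\end{equation}

We have $\partial x_1=-p^j\psi\cup x$. Hence $\omega=x_1\cup y'-p^j\psi\cup z$ is a $2$-cocycle with values in $(\cO/p^m)(1)$, and its local invariants sum to zero.

At places in $S$ we have $\psi=0$. The invariant then vanishes if $w\mid p$, by orthogonality of the local conditions, and it is killed by $p^C$ otherwise. At the other places of $\Sigma$, write $p^Cy'=\partial b$ modulo $p^m$. Then $p^C\omega$ is locally cohomologous to
\[
-p^j\psi\cup(p^Cz+x\cup b).
\]
For $w\in Q$, this class is killed by a bounded power of $p$, by our choice of $z$. At $\fl$, the cocycle in parentheses is unramified, with value $p^Ch(g)$ at Frobenius. As $\psi$ is totally ramified there, the invariant is a unit times $p^{j+C}h(g)$. By transport of structure, the invariant at $\bar\fl$ is, up to sign, the same unit times $p^{j+C}h(cgc^{-1})$. Now \eqref{eq:obs} follows from \eqref{eq:h}.

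\emph{Step 4: Fitting ideals.} Let $\Lambda=\cO[\Z/p^m]$, with Galois action through $\psi$. The ring $B$ is a quotient of $\Lambda$. On finitely generated $\Lambda$-modules $M$, the functor of $T\otimes M$-valued cocycles unramified outside $\Sigma$ is represented by a finitely generated module. The local cocycles at $w\mid p$ are similarly represented by an $\cO$-module, and $\cL_w$ determines a torsion-free quotient of that module. Requiring cocycles to factor through these quotients defines a subfunctor, represented by a $\Lambda$-module $Y$.

The module $Y$ has at most $C$ generators. For each character $\chi$ of $\Z/p^m$,
\[
\dim Y\otimes_\chi\overline{\Q}_p=\dim\Sel_\cL(U\otimes\chi)+N .
\]
Let $Y^0$ be the analogous $\cO$-module for $S\cup Q$ with no twist, and let $r$ be its rank. The elements $g$ and $cgc^{-1}$ have no eigenvalue $1$. So the kernel of the surjection $Y\otimes_\Lambda\cO/p^m\to Y^0/p^m$ is killed by $p^C$.

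Lift a basis of $Y^0$ modulo torsion to elements $y_1,\dots,y_r$ of $Y\otimes_\Lambda B$. Their span contains $p^C(Y\otimes_\Lambda B)$. Hence
\begin{equation}\label{eq:fitt}
p^C\in\Fitt_r(Y\otimes_\Lambda B).
\end{equation}
Every relation among the $y_i$ has the form $\sum b_i\epsilon y_i=0$. Suppose that $p^k$ divides all the $b_i$ in all relations, with $k\le m$. Then $y_i\mapsto p^{m-k}x(y_i)$ defines a map from their span to $B$. Composing it with multiplication by $p^C$ gives a lift of $p^{m-k+C}x$ as in Step 3. So $k\le C$ by \eqref{eq:obs}. Thus some relation has a coefficient $b_i$ of bounded valuation, and therefore
\[
p^C\epsilon\in\Fitt_{r-1}(Y\otimes_\Lambda B).
\]

The argument for \eqref{eq:fitt} applies equally to the other three Selmer groups. Multiply $\Fitt_{r-1}(Y)$ by the three corresponding Fitting ideals. For large $m$ the product has nonzero image in $B$, so it is a nonzero ideal of $\Lambda$. Some character $\chi$ of $\Z/p^m$ does not kill it. This is the required twist.
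\end{proof}

\section{Nonvanishing of twists}

\subsection{Central zeros and Selmer classes}
We keep the notation of \S\ref{ss:sel}.

\begin{theorem}\label{thm:selmer}
If $L(\frac12,\Pi\otimes\chi)=0$, then $H^1_f(E,V_\chi)\ne0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:nv}, assuming Theorem~\ref{thm:selmer}]
The inertia groups at the places $\fp_\tau$ generate a subgroup $\prod_\tau(1+p\Z_p)$ of finite index in $\Gamma^-$. Extend the tautological character of one factor to a character $\chi_0$ of $\Gamma^-$. As a Hecke character, $\chi_0$ is $z/\bar z$ at one archimedean place and trivial at the others.

Enlarge $S$, and apply Proposition~\ref{prop:twist} to $V_1$ and $V_{\chi_0}$. Let $\chi$ be the resulting character. The dimensions of $\cL_f$ for $V_\chi$ and $V_{\chi\chi_0}$ differ by one. By Lemma~\ref{lem:family} and \eqref{eq:parity}, exactly one of these two representations has $H^1_f=0$.

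We compute the root number of $\Pi\otimes\chi\chi_0$ with an additive character trivial on $\A$. Each inert place contributes $1$, and so does each pair of split places. At a complex place, the root number of $(z/\bar z)^a$, for $a\in\frac12+\Z$, is the sign of $a$, up to a sign independent of $a$ \cite[Proposition 2.1]{GGP}. There are $n-1$ negative exponents at one place, and $n$ at each of the others. Since $[F:\Q]$ is even, the root number is $-1$.

Theorem~\ref{thm:selmer} now gives $H^1_f(E,V_{\chi\chi_0})\neq0$. Hence $H^1_f(E,V_\chi)=0$. A second application of that theorem gives $L(\frac12,\Pi\otimes\chi)\ne0$.
\end{proof}

The rest of the paper proves Theorem~\ref{thm:selmer}. Put $U=V_\chi$, and assume that $L(\frac12,\Pi\otimes\chi)=0$. At each $\tau$, write the parameter of $\Pi\otimes\chi$ as $\bigoplus(z/\bar z)^{a_i}$ with $a_1>\dots>a_N$. Let $r=r_\tau$ be the number of positive $a_i$.

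\subsection{A singular theta lift}

\begin{lemma}\label{lem:theta}
There are a unitary group in $N+2$ variables, of signatures $(r_\tau+1,N-r_\tau+1)$, and a cuspidal representation $\Psi$ of it, with the following properties.
\begin{enumerate}
\item At split places, $\Psi_v$ is unitarily induced from $(\Pi_w\otimes\chi_w)\boxtimes\id_{\GL_2}$.
\item At all inert places, with at most one exception $v_2$, it has a vector fixed by a hyperspecial subgroup, and its base change is $\Pi_v\boxplus|\cdot|^{1/2}\boxplus|\cdot|^{-1/2}$.
\item $\Psi_\tau$ is a lowest weight module. Its lowest $K$-type has highest weight $\lambda+\rho_n-\rho_c$, where $\rho_n,\rho_c$ are the half sums of the noncompact and compact positive roots, and
\[
\lambda=(a_1,\dots,a_r,-\tfrac12\,;\ \tfrac12,a_{r+1},\dots,a_N).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Descend $\Pi\otimes\chi$ to an automorphic representation $\sigma'$ of $G_0$ which is spherical at the inert places. All dimensions are even, so we use the theta correspondence with trivial splitting characters.

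At a finite place, $\sigma'_v$ has a nonzero lift to the split space of dimension $N$. At an inert place it has none in dimension $N-2$, since it is unramified and tempered. At a real place it lifts to signatures $(r,N-r)$ and $(r+1,N-r+1)$, and the second lift satisfies (3) \cite{KV}.

Suppose first that these local spaces of dimension $N$ come from a global space $W'$. The global lift of $\sigma'$ to $W'$ vanishes by the Rallis inner product formula \cite{GQT}, since the central value is zero.

Otherwise, change the local space at one inert place $v_2$ to obtain a global space $W'$. By the conservation relation \cite{SZ}, $\sigma'_{v_2}$ first occurs in the new tower in dimension $N+2$. So again the lift to $W'$ vanishes.

In both cases, the lift $\Psi$ to the sum of $W'$ and a hyperbolic plane is cuspidal, by the tower property. All its local lifts are nonzero. So are the local doubling integrals, by \cite[\S11]{GQT} at finite places and by compactness of $G_0$ at real places. Since $L(\frac32,\Pi\otimes\chi)\neq0$, the inner product formula shows that $\Psi\ne0$. Properties (1) and (2) are the explicit forms of the split \cite{Mi} and unramified correspondences.
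\end{proof}

\subsection{A $p$-adic family}
At $\fp=\fp_\tau$, the representation $\Pi_\fp\otimes\chi_\fp$ is induced from distinct unitary characters $\mu_1,\dots,\mu_N$. They decompose $D_{\mathrm{dR}}(U)$ into lines. Order them so that the first $r$ lines span a complement to $\mathrm{Fil}^0$. These $r$ lines define a saturated $(\varphi,\Gamma)$-submodule $D^+\subset D_{\mathrm{rig}}(U)$ over the Robba ring $\cR$. Its Hodge--Tate weights are the positive weights $a_i+\frac12$, $i\le r$.

By Lemma~\ref{lem:theta}(1), the normalized Jacquet module of $\Psi_\fp$ has the exponent
\[
(\nu_1,\dots,\nu_{N+2})=(\mu_1,\dots,\mu_r,\ |\cdot|^{-1/2},\ |\cdot|^{1/2},\ \mu_{r+1},\dots,\mu_N).
\]
To a weight $\lambda$ and an exponent $(\nu_i)$ one attaches the characters $\delta_i(x)=x^{\lambda_i+1/2}\nu_i(x)|x|^{1/2}$ of $\Q_p^\times$. They record the weight and the eigenvalues of the normalized $U_p$-operators. For $\Psi$, our choices give
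\begin{equation}\label{eq:delta}
\cR(\delta_1\cdots\delta_r)=\det D^+,\qquad\delta_{r+1}=1,\qquad\delta_{r+2}(x)=x|x|.
\end{equation}
At $\bar\fp$ we use the dual data, which have the same shape with $r$ replaced by $N-r$.

Let $S'$ be a nonempty finite set of split places prime to $p$, containing all such places where $\Psi$ is ramified. For $v\in S'$, the Jacquet module of $\Psi_v$ for the parabolic subgroup of type $(1,N,1)$ has the exponent $(|\cdot|^{-1/2},|\cdot|^{1/2})$ on $\GL_1\times\GL_1$. Take a small level at $v$ with an Iwahori factorization. The Hecke operators of the contracting elements of $\GL_1\times\GL_1$ commute, and their nonzero eigencharacters are exponents. Adjoin these operators to the $U_p$-operators and the spherical Hecke algebra. Then $\Psi$ contains a holomorphic cuspidal eigenform for this commutative algebra, with the eigenvalues just specified.

We use the theory of families of overconvergent cusp forms, due to Andreatta--Iovita--Pilloni \cite{AIP} and available for Shimura varieties of abelian type by Boxer--Pilloni \cite[\S\S5--6]{BP}. Over a small disc in weight space, the locally analytic overconvergent cusp forms of bounded slope form a finite projective module. Its fibre at a locally algebraic weight which is dominant for the compact roots contains the classical cusp forms of that slope. At sufficiently regular such weights, the fibre consists of classical forms.

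Apply this along the line of weights $\lambda+j(N+1,N,\dots,0)$, at all $\tau$ simultaneously and with fixed nebentypus. The Hecke algebra is finite and torsion-free over the disc. Normalize a component through our eigenform. We obtain a smooth affinoid curve $Y$ with a point $y_0$ corresponding to $\Psi$, at which classical points of very regular weight accumulate. At these classical points the base change is a sum of conjugate self-dual cuspidal representations, and so it is tempered.

Their Galois representations interpolate to a pseudocharacter on $Y$ \cite[\S7.5]{BC1}. After passing to a finite cover and shrinking, it is the trace of a continuous representation $R$ on a free $\cO(Y)$-module, which is a direct sum of generically absolutely irreducible ones. The fibre $R_0$ at $y_0$ has the three constituents
\[
U,\qquad\bL,\qquad\bL(1).
\]
The representation $R$ is unramified outside $p$, $S'$ and $v_2$.

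Let $R'$ be the summand whose fibre contains $\bL$. It is not a character. Otherwise, by purity at the classical points, its Sen weights at $\fp$ and $\bar\fp$ would have sum $1$ on all of $Y$, and this fails at $y_0$.

Following Ribet's method, change the lattice in $R'$ at $y_0$ so that $\bL$ is the only irreducible quotient of the fibre. For this, take over the completed local ring the lattice generated by a vector in the image of a lift of the idempotent of $\bL$. Then $R_0$ has a quotient which is a nonsplit extension
\begin{equation}\label{eq:ext}
0\to U'\to\mathcal E\to\bL\to0,\qquad U'=U\ \text{ or }\ U'=\bL(1).
\end{equation}

\subsection{Local conditions on the extension}

\begin{lemma}\label{lem:away}
The extension \eqref{eq:ext} splits at every place above $S'$.
\end{lemma}

\begin{proof}
Let $w$ be such a place. The operators at $v$ give an analytic character $\nu$ of $E_w^\times$ which specializes to $|\cdot|^{-1/2}$ at $y_0$. At a classical point $y$, it is the first $\GL_1$-exponent of a tempered representation of $\GL_{N+2}(E_w)$, and hence the top end of a segment. By local--global compatibility, $\nu_y|\cdot|^{1/2}$ occurs in the kernel of the monodromy operator of $R_y$. Thus $R_y$ has an eigenvector for the Weil group with this character.

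This is a closed condition on $y$. So $R_0$ has a nonzero vector fixed by the Weil group. Neither $U$ nor $\bL(1)$ has such a vector. Therefore it maps nontrivially to the quotient $\bL$, and its image in $\mathcal E$ gives a splitting.
\end{proof}

\begin{lemma}\label{lem:atp}
Let $w\mid p$. If $U'=\bL(1)$, then \eqref{eq:ext} splits at $w$. If $U'=U$, then its class lies in $H^1_f(E_w,U)$.
\end{lemma}

\begin{proof}
By symmetry we may take $w=\fp$. Put $\Delta=\delta_1\cdots\delta_{r+1}$. The slopes are bounded on $Y$. So at classical points with $j$ large, the refinement is numerically noncritical and its Frobenius eigenvalues have widely separated valuations. There $D_{\mathrm{rig}}(R_y)$ is strictly trianguline with parameters $\delta_{i,y}$, and $\Hom(\cR(\Delta_y),\wedge^{r+1}D_{\mathrm{rig}}(R_y))$ is a line.

Since $Y$ is a smooth curve, the results of Kedlaya--Pottharst--Xiao apply without modifying it. By \cite[Corollary 6.3.10]{KPX}, near $y_0$ the module $D_{\mathrm{rig}}(R)[1/t]$ has a filtration with graded pieces $\cR_Y(\delta_i)[1/t]$. By \cite[Theorem 6.3.9]{KPX}, applied to the dual of $\wedge^{r+1}R$, there is a map $\cR_Y(\Delta)\to\wedge^{r+1}D_{\mathrm{rig}}(R)$ which is nonzero at $y_0$. It lands in the determinant of the $(r+1)$-st step of the filtration, because it does so at the classical points.

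Specialize to $y_0$. We obtain a saturated submodule $D\subset D_{\mathrm{rig}}(R_0)$ of rank $r+1$, such that $D[1/t]$ has the constituents $\cR(\delta_i)[1/t]$, $i\le r+1$. We also obtain a nonzero map $\cR(\Delta)\to\det D$.

Filter $D$ by a Jordan--H\"older series of $R_0$ which refines \eqref{eq:ext}. The $N+2$ constituents of $D_{\mathrm{rig}}(R_0)[1/t]$ are pairwise distinct. So the graded piece of $D$ in $D_{\mathrm{rig}}(U)$ is a submodule of $D^+$ of full rank. The piece in $D_{\mathrm{rig}}(\bL)=\cR$ is nonzero, and the piece in $D_{\mathrm{rig}}(\bL(1))$ is zero.

By \eqref{eq:delta}, it follows that $\det D=t^k\cR(\Delta)$ with $k\ge0$. Moreover $k=0$ only if the first two pieces are all of $D^+$ and all of $\cR$. Since $H^0(t^k\cR)=0$ for $k>0$, we do have $k=0$.

Hence the image of $D$ in $D_{\mathrm{rig}}(\mathcal E)$ maps onto $\cR$. If $U'=\bL(1)$, this image splits the extension. If $U'=U$, it is an extension of $\cR$ by $D^+$. Such an extension is de Rham, because the weights of $D^+$ are positive. So the class lies in $H^1_g(E_\fp,U)$, which equals $H^1_f(E_\fp,U)$ by purity.
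\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:selmer}]
If $U'=U$, then Lemma~\ref{lem:atp} shows that \eqref{eq:ext} is a nonzero element of $H^1_f(E,U)$.

Suppose that $U'=\bL(1)$. By Kummer theory and Lemmas~\ref{lem:away} and~\ref{lem:atp}, the class of \eqref{eq:ext} lies in
\[
\fo_E[1/v_2]^\times\otimes\bL=\fo_F[1/v_2]^\times\otimes\bL,
\]
where $v_2$ is omitted if it does not occur. All its logarithms at the places above $p$ vanish. Their sum is its valuation at $v_2$ times the logarithm of the norm of $v_2$, and the latter is nonzero. So the class lies in $\fo_F^\times\otimes\bL$. By Leopoldt's conjecture for $F$ \cite{Br}, it is zero. This contradicts the fact that \eqref{eq:ext} is nonsplit.
\end{proof}

\end{document}
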